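\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\spn}{\operatorname{span}}
\newcommand{\vertx}{\operatorname{vert}}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\N}{\mathcal N}

\begin{document}

\title{Linkedness and number of vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Larman and Mani asked in 1970 whether the graph of every $d$-dimensional
polytope is $\lfloor d/2\rfloor$-linked. Gallivan found counterexamples with few
vertices, and Werner and Wotzlaw asked whether the answer becomes positive when
the number of vertices is large. We show that it does. With finitely many
combinatorial exceptions in each dimension, any $d$ vertices of a
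$d$-dimensional polytope are the roots of a complete minor, and $d$ is the
largest such number. We also determine how many roots can be prescribed in a
polytope of arbitrary size. In particular, every $6$-dimensional polytope is
$3$-linked.
\end{abstract}

\maketitle

\section{Introduction and main theorem}\label{sec:intro}

A polytope is \emph{$k$-linked} if it has at least $2k$ vertices and any $k$
disjoint pairs of vertices can be joined by $k$ disjoint paths in its graph.
Linkedness strengthens connectivity, for which Balinski \cite{Balinski} gave the
exact answer: the graph of a $d$-dimensional polytope is $d$-connected.

Larman and Mani \cite{LM} proved that every $d$-dimensional polytope is
$\lfloor(d+1)/3\rfloor$-linked and asked whether it is always
$\lfloor d/2\rfloor$-linked. This is true for simplicial polytopes \cite{LM},
for cubical polytopes \cite{BPU}, and, by a theorem of Thomas and Wollan
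\cite{TW}, for polytopes of minimum degree at least $5d$. Gallivan
\cite{Gallivan} showed that it is false for $d=8$, $d=10$, and $d\ge12$.

Werner and Wotzlaw \cite{WW} determined the minimal linkedness of polytopes with
at most $(6d+7)/5$ vertices. They observed that the known counterexamples simply
lack the vertices needed for detours around missing edges, and raised the
following question \cite[Problem~2]{WW}:

\begin{quote}
Does there exist a number $N(d)$ such that all $d$-dimensional polytopes with at
least $N(d)$ vertices are $\lfloor d/2\rfloor$-linked?
\end{quote}
Connectivity alone cannot decide this. As is well known, adding $2k-4$ universal
vertices to a $5$-connected planar graph with a nontriangular face gives
arbitrarily large $(2k+1)$-connected graphs that are not $k$-linked.

Theorem~\ref{thm:main} answers the question affirmatively and is proved in
Section~\ref{sec:proof}. Werner and Wotzlaw also asked whether
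$N(d)=3\lfloor d/2\rfloor$ suffices. Our value is much larger, and we do not
settle that sharper form. Section~\ref{sec:all} drops the assumption on the size
and solves their Problem~1, which concerns dimension $6$.

Both proofs have a step resembling the \emph{face nesting} of Deza, Mart\'inez-Rubio, Pe\~na and
Wirth \cite{DMPW}, who bound the facial distance by moving two faces
$L\subseteq U$ towards each other one dimension at a time, always taking the
better of two available moves. In Section~\ref{sec:proof} we raise $L$ so that
many facets still contain it. In Section~\ref{sec:all} we lower $U$ to one of
the two facets of \cite[Lemma~2.1]{DMPW} so as to destroy affine dependences. We
also use the hyperplane argument of Balinski \cite{Balinski}, the induction over
vertex figures of Gr\"unbaum \cite{Grunbaum}, and the idea of routing terminals
into a complete minor \cite{LM,RS}.

In what follows, $P$ is a $d$-dimensional polytope lying in a hyperplane of
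$\mathbb R^{d+1}$ that misses the origin. Affine and linear independence of
vertices then coincide, and we just say \emph{independent}. Both $\emptyset$ and
$P$ count as faces, with $\dim\emptyset=-1$. Paths, connected sets and adjacency
refer to the graph of $P$. A set $T\subseteq\vertx(P)$ \emph{roots a complete
minor} if there are pairwise disjoint, pairwise adjacent, connected sets
$X_t\ni t$ for $t\in T$, called \emph{branch sets}. Disjoint pairs $\{s,t\}$ in
such a set $T$ are joined by disjoint paths inside the sets $X_s\cup X_t$.

\begin{thm}\label{thm:main}
Let $P$ be a polytope of dimension $d\ge2$ with more than $(3d^2)^d$ facets or
more than $(3d^2)^{d^2}$ vertices. Then every set of $d$ vertices of $P$ roots a
complete minor. In particular, $P$ is $\lfloor d/2\rfloor$-linked. For $d\ge3$,
no lower bound on the size of $P$ gives the same conclusion for $d+1$ vertices.
\end{thm}

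\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Besides Balinski's theorem we need two known results. The first is
\cite[Theorem~3.1]{Sallee}.

\begin{lem}\label{lem:half}
If a linear functional $\ell$ is positive somewhere on a polytope, then any two
vertices with $\ell\ge0$ are joined by a path whose inner vertices satisfy
$\ell>0$.
\end{lem}

The second is a matroid version of Menger's theorem. In a digraph, let $T$ be a
set of vertices, let $Z$ be a set of vertices without outgoing arcs, called
\emph{sinks}, and let $r$ be the rank function of a matroid on $Z$. A
\emph{routing} of size $\mu$ consists of $\mu$ disjoint directed paths from $T$
to $Z$, possibly of length zero, whose last vertices are independent in the
matroid. A \emph{cut} is a pair $(S,B)$ such that $B\subseteq Z$ and the vertex
set $S$ meets every directed path from $T$ to $Z\setminus B$.

\begin{lem}\label{lem:flow}
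Give each vertex $v$ a capacity $c(v)\in[0,1]$, and let $\mu\ge0$ be an integer
with $c(S)+r(B)\ge\mu$ for every cut $(S,B)$. Then for every vertex set $H$ some
routing of size $\mu$ uses at most $c(H)$ vertices of $H$.
\end{lem}

Indeed, consider the flows of value $\mu$ from $T$ to $Z$ in which each
$B\subseteq Z$ absorbs at most $r(B)$. By the max-flow min-cut theorem for such
flows \cite{Fujishige,LawlerMartel}, one of them sends at most $c(v)$ through
each vertex $v$. Those that send at most $1$ through each vertex form an
integral polytope \cite{EG,Fujishige}. Hence the total flow through $H$ is
minimized over this polytope by an integral flow, which contains a routing.
Unless capacities are specified, we take $c\equiv1$.

\medskip

Let $L\ne P$ be a face and let $\pi$ be the projection modulo $\spn L$. It maps
the cone over $P$ onto the cone over the quotient polytope $P/L$, whose faces
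correspond to the faces $E\supseteq L$ of $P$.

If $\dim E=\dim L+1$, we call $\vertx(E)\setminus L$ a \emph{block} and identify
it with the vertex $E/L$ of $P/L$. The map $\pi$ sends a block into one ray. By
Lemma~\ref{lem:half} applied to $E$,
\begin{equation}\label{eq:block}
\text{every block is connected and contains a neighbor of each vertex of $L$.}
\end{equation}
If $\dim E=\dim L+2$, then $\vertx(E)\setminus L$ is again connected. It
consists of two blocks and a possibly empty remainder, the \emph{bridge} between
them. Blocks and bridges are pairwise disjoint.

For a set $\K$ of blocks, let $\Gamma(\K)$ be the union of these blocks and of
all bridges between two of them. Define a digraph $\N(\K)$ on $\vertx(P)$ as
follows. A vertex outside $L\cup\Gamma(\K)$ has arcs to all its neighbors. A
vertex of $\Gamma(\K)$ in the bridge of $E$ has arcs to its neighbors in
$E\setminus L$. The vertices of $L$ and of the blocks in $\K$ are the sinks.
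Thus a directed path to a sink that meets a bridge of $\Gamma(\K)$ ends in one
of the two blocks of that bridge.

\begin{lem}\label{lem:escape}
Let $U\supseteq L$ be a face whose blocks all belong to $\K$, let $A\supseteq L$
be a linear subspace, and let $y$ be a vertex. Suppose that either
\begin{itemize}
\item[(a)] $U=P$ and $y\notin A$, or
\item[(b)] $y\in A$, $y\notin U\cup\Gamma(\K)$, and $\dim A\le\dim U+1$.
\end{itemize}
Then $\N(\K)$ has a directed path from $y$ to a sink that avoids $A$, except for
its first vertex in case {\rm(b)}.
\end{lem}

\begin{proof}
We first find a functional $\ell$ that vanishes on $A$ and is positive on a
block of $U$. In case (a) take any $\ell$ vanishing on $A$ with $\ell(y)>0$,
and note that $\pi(y)$ is a nonnegative combination of images of blocks. In case
(b) we have $y\in A\setminus\spn U$ and $\dim A\le\dim\spn U$, so
$\spn U\not\subseteq A$. Since $L$ and the blocks of $U$ span $\spn U$, one of
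these blocks lies outside $A$.

Lemma~\ref{lem:half} gives a path from $y$ to that block with $\ell>0$ at all
vertices after $y$. Follow it to its first vertex $w$ in $\Gamma(\K)$. In both
cases $\ell(w)>0$. If $w$ lies in a block, we are done. If $w$ lies in the
bridge of $E$, then $\ell$ is positive on one of the two blocks of $E$.
Lemma~\ref{lem:half} applied to $E$ continues the path, through vertices with
$\ell>0$, until it first meets a block.
\end{proof}

\begin{lem}\label{lem:lift}
Let $\K$ be the set of blocks of a face $U\supsetneq L$, and consider disjoint
directed paths in $\N(\K)$ that end in distinct blocks of $\K$. If these blocks
root a complete minor in $U/L$, then the first vertices of the paths root a
complete minor in $P$. Each branch set consists of its path and of vertices of
$\Gamma(\K)$, and contains a block.
\end{lem}

\begin{proof}
For $q\in\K$ let $Y_q$ be the union of $q$ and the path ending in $q$, if there
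is one. These sets are disjoint and connected. Let $E/L$ be an edge of $U/L$
with ends $q,q'$. The connected set $\vertx(E)\setminus L$ meets $Y_q$ and
$Y_{q'}$ and none of the other sets. Take a shortest path in it from $Y_q$ to
$Y_{q'}$ and add its inner vertices to $Y_q$. As bridges are disjoint, this can
be done for all edges of $U/L$. Finally replace each branch set $X$ in $U/L$ by
$\bigcup_{q\in X}Y_q$.
\end{proof}

The next criterion is used in both this section and the next. For $d\le4$ and
four roots it follows from the work of Fabila-Monroy and Wood \cite{FW}.

\begin{prop}\label{prop:indep}
Let $T\subseteq\vertx(P)$, and let $U$ be a face such that $T\cap U$ is
independent and $\dim U+1\ge|T|$. Then $T$ roots a complete minor.
\end{prop}

\begin{proof}
Suppose first that $T$ itself is independent. We use induction on $|T|$, the
case $|T|\le1$ being trivial. Pick $s\in T$, put $L=\{s\}$, let $\K$ be the set
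of all blocks, and let $r(B)=\dim\spn\pi(B)$. We route $T\setminus\{s\}$ in
$\N(\K)$. If a cut had $|S|+r(B)<|T|-1$, then $A=\spn(S\cup B\cup\{s\})$ would
miss some $y\in T$. Lemma~\ref{lem:escape}(a) would then give a directed path
from $y$ to a sink avoiding $S\cup B$, which is impossible. So there is a
routing of size $|T|-1$. Its paths end in blocks that are independent vertices
of $P/L$, and these root a complete minor by induction. Apply
Lemma~\ref{lem:lift} and add the branch set $\{s\}$, which is adjacent to the
others by \eqref{eq:block}.

In the general case put $L=\emptyset$, so that blocks are single vertices and
bridges are empty. Let $\K$ consist of the vertices of $U$ and let
$r(B)=\dim\spn B$. Suppose that a cut for $T$ has $|S|+r(B)<|T|$. The
independent set $(T\cap U)\setminus S$ lies in $B$, so some $y\in T$ is outside
$S\cup U$. Lemma~\ref{lem:escape}(b) with $A=\spn(S\cup B\cup\{y\})$ gives a
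contradiction. Hence $T$ can be routed to an independent set of vertices of $U$.
The first part, applied to $U$, and Lemma~\ref{lem:lift} finish the proof.
\end{proof}

For the rest of this section $d\ge2$. Call a face $L$ \emph{wide} if
$\dim L\le d-2$ and, for every set of at most $3d^2$ blocks, some facet of $P$
contains $L$ and none of these blocks. Every facet containing a wide face
contains a block, so a wide face has more than $3d^2$ blocks.

\begin{lem}\label{lem:wide}
If $P$ has more than $(3d^2)^d$ facets, then it has a wide face.
\end{lem}

\begin{proof}
Begin with $L=\emptyset$. Suppose that $\dim L\le d-2$ and $L$ is not wide. Then
some block lies in at least a fraction $1/(3d^2)$ of the facets containing $L$.
Replace $L$ by the face generated by $L$ and this block. If this could be done
$d$ times, we would reach a facet contained in more than one facet.
\end{proof}

Blocks may be large, so that several paths may have to cross the same block. The
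next lemma confines this to a small set $\D$ of blocks.

\begin{lem}\label{lem:start}
Let $L$ be a wide face and $T$ a set of $d$ vertices. There are a set $\D$ of at
most $d+\binom{d+1}2$ blocks and disjoint connected sets $C_t\ni t$, $t\in T$,
with the following properties, where $\K$ is the set of blocks not in $\D$.
\begin{itemize}
\item[(i)] Every face containing $L$ and a vertex of $T\setminus L$ contains a
block of $\D$.
\item[(ii)] Each $C_t$ avoids $\Gamma(\K)$ and contains a vertex of $L$ or a
block.
\end{itemize}
\end{lem}

\begin{proof}
For each $t\in T\setminus L$, put into $\D$ one block of the smallest face
containing $L$ and $t$. Then (i) holds and persists when $\D$ grows. It implies
that $T$ avoids $\Gamma(\K)$.

Suppose that sets $C_t$ satisfying (ii) have been found for $\mu<d$ of the
vertices $t$, and that $|\D|\le d+\binom{\mu+1}2$. In $\N(\K)$ let $r(B)$ be
$|B\cap L|$ plus the number of blocks that meet $B$. We claim that there is a
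routing of size $\mu+1$. Otherwise some cut has $|S|+r(B)\le\mu$. Moving
$B\cap L$ into $S$, we may assume that $B\cap L=\emptyset$. Pick
$y\in T\setminus S$.

If $\vertx(L)\subseteq S$, then $y\notin L$, and $A=\spn(S\cup B\cup\{y\})$ has
dimension at most $|S|+r(B)+1\le d$. Take a facet $U\supseteq L$ that contains
no block of $\D$. By (i) we have $y\notin U$, and Lemma~\ref{lem:escape}(b)
contradicts the definition of a cut.

Otherwise pick $f\in\vertx(L)\setminus S$. By (ii) and \eqref{eq:block}, each
set $C_t\cup\{f\}$ contains a directed path from $t$ to $L$. So $S$ meets all
$\mu$ sets $C_t$. It follows that $B=\emptyset$ and that $S$ lies in the union of
these sets, hence avoids $\Gamma(\K)$. As $|S|<d$, Balinski's theorem gives a
path from $y$ to $f$ that avoids $S$. Stop it at its first vertex in
$L\cup\Gamma(\K)$ and, if this vertex is in a bridge, continue through the
bridge to one of its blocks. This is a directed path to a sink that avoids $S$,
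again a contradiction.

Replace the old sets $C_t$ by the $\mu+1$ paths of the routing, each together
with the block in which it ends, if any. Move these blocks from $\K$ to $\D$. A
path that met a bridge of $\Gamma(\K)$ ended in one of its blocks, so (ii) holds
for the new $\K$. Repeating this for $\mu=0,\dots,d-1$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every vertex is the intersection of $d$ facets. So under either hypothesis $P$
has more than $(3d^2)^d$ facets, and it has a wide face $L$. Let $T$ be a set of
$d$ vertices, and take $\D$ and the sets $C_t$ from Lemma~\ref{lem:start}. Since
\[
 d+\binom{d+1}2+d(d+1)=\frac{d(3d+5)}2\le3d^2,
\]
there are a set $\HH$ of $d(d+1)$ blocks not in $\D$ and a facet $U\supseteq L$
that contains no block of $\D\cup\HH$. By (i), $T\cap U\subseteq L$.

\medskip\noindent
{\sc Case 1: $\vertx(L)$ is independent}. Then so is $T\cap U$, and
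Proposition~\ref{prop:indep} applies.

\medskip\noindent
{\sc Case 2: $\vertx(L)$ is dependent}. Let $\K$ now be the set of blocks of
$U$. The sets $C_t$ avoid $\Gamma(\K)$ and the blocks of $\HH$. In $\N(\K)$
contract each block of $\HH$ to a single vertex of capacity $d/(d+1)$, give all
other vertices capacity $1$, and put
\[
 r(B)=|B\cap L|+\dim\spn\pi(B).
\]
We show that every cut satisfies
\begin{equation}\label{eq:cut}
 c(S)+r(B)\ge d.
\end{equation}
As before, we may assume that $B\cap L=\emptyset$. If $S$ meets every $C_t$,
then $c(S)\ge d$. So suppose that $S$ avoids $C_y$ for some $y\in T$. By (ii)
and \eqref{eq:block}, this forces $\vertx(L)\subseteq S$. Hence $y\notin L$, and
so $y\notin U$.

Let $A$ be the span of $S$, $B$ and $y$, where a contracted vertex stands for
its whole block. Each such block adds at most one dimension to $\spn L$, and the
vertices of $L$ are dependent. Therefore
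\[
 \dim A\le(|S|-1)+r(B)+1=|S|+r(B).
\]
If this were at most $d$, Lemma~\ref{lem:escape}(b) would give a directed path
from $y$ to a sink that avoids $S\cup B$, also after the contraction. Thus
$|S|+r(B)\ge d+1$, and
\[
 c(S)+r(B)\ge\frac d{d+1}\bigl(|S|+r(B)\bigr)\ge d.
\]

By \eqref{eq:cut} and Lemma~\ref{lem:flow}, there is a routing of size $d$ that
uses at most $\frac d{d+1}|\HH|=d^2$ contracted vertices. Blocks are connected,
so it gives a routing in $\N(\K)$ that misses at least $d$ blocks of $\HH$.

The paths that do not end in $L$ end in blocks that are independent vertices of
$U/L$. Proposition~\ref{prop:indep} and Lemma~\ref{lem:lift} extend these paths
to pairwise adjacent branch sets by adding only vertices of $\Gamma(\K)$. The
paths that end in $L$ avoid $\Gamma(\K)$. To each of them add its own unused
block of $\HH$, which gives a connected set by \eqref{eq:block}. We now have $d$
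disjoint connected sets, each of which contains a vertex of $T$ and a block. By
\eqref{eq:block}, any of them that contains a vertex of $L$ is adjacent to all
the others. Hence $T$ roots a complete minor.

\medskip

It remains to show that $d$ cannot be replaced by $d+1$ when $d\ge3$. Following
\cite[Theorem~2.3]{WW}, let $P$ be the $(d-3)$-fold pyramid over an arbitrarily
large $3$-dimensional polytope $Q$ with a quadrilateral facet. Let $T$ consist
of the four vertices of this facet and the $d-3$ apexes. A complete minor rooted
at $T$ would give disjoint paths in $Q$ that join the two pairs of opposite
vertices of the quadrilateral. This is impossible in a planar graph.
\end{proof}

Werner and Wotzlaw \cite[Theorem~2.3]{WW} show that for $d\ge2$ and every
$N\ge d+2$ some $d$-dimensional polytope with $N$ vertices is not
$(\lfloor d/2\rfloor+1)$-linked. Their function of two variables is therefore
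eventually constant in $N$.

\begin{cor}\label{cor:exact}
Let $d\ge2$ and $N>(3d^2)^{d^2}$. The largest $k$ such that all $d$-dimensional
polytopes with $N$ vertices are $k$-linked is $\lfloor d/2\rfloor$.
\end{cor}

\section{Polytopes of arbitrary size}\label{sec:all}

Let $k(d)$ be the largest $k$ such that all $d$-dimensional polytopes are
$k$-linked. Werner and Wotzlaw \cite{WW} and Gallivan \cite{Gallivan} proved,
respectively, the lower and the upper bound in
\[
 \lfloor(d+2)/3\rfloor\le k(d)\le\lfloor(2d+3)/5\rfloor.
\]
The first gap occurs at $d=6$; see \cite[Problem~1]{WW} and
\cite[Section~2]{VADU}. The following result gives the exact threshold for
rooted complete minors, and with it the value of $k(d)$ in every dimension.

\begin{prop}\label{prop:all}
If $d+1\ge m+\lfloor m/4\rfloor$, then every set of $m$ vertices of $P$ roots a
complete minor. For each $m\ge4$ this fails for some polytope of dimension one
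less than the threshold. Consequently $k(d)=\lfloor(2d+3)/5\rfloor$ for all
$d\ge1$, and $k(6)=3$.
\end{prop}

A \emph{circuit} is a minimal dependent set of vertices. The signs in its linear
dependence divide it into two \emph{sides}. Each side has at least two elements,
since vertices are extreme points. A face that misses an element of a circuit
misses one on each side. Call a set \emph{cyclic} if it is a union of circuits.
Then no face misses exactly one element of a cyclic set.

For any two vertices $a\ne b$ of a polytope, some facet contains $b$ and misses
$a$. We use this repeatedly, first in a step resembling face nesting.

\begin{lem}\label{lem:step}
Let $D$ be a cyclic set of vertices of a face $U$, and suppose that some face of
$P$ misses exactly two elements $a,b$ of $D$. Let $h_a,h_b$ be facets of $U$ with
$a\in h_b\setminus h_a$ and $b\in h_a\setminus h_b$. For one of these two
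facets, there are four elements of $D$ that lie in no circuit contained in both
$D$ and that facet.
\end{lem}

\begin{proof}
A circuit in $D$ contains neither of $a,b$, or contains both on opposite sides.
So if $h_a$ misses three elements of $D$, we can take these and $b$. The same
goes for $h_b$. Otherwise $h_a$ misses exactly two elements $a,a'$ of $D$, and
$h_b$ misses exactly two elements $b,b'$. A circuit in $D$ that contains one of
$a,a',b,b'$ then contains all of them, with $a,b'$ on one side and $a',b$ on the
other. Thus the four elements are distinct, and either facet will do.
\end{proof}

For a product of two simplices, the next lemma says that a bipartite graph with
$m$ edges becomes a forest after deleting at most $m/4$ vertices. That case is
due to Alon, Mubayi and Thomas \cite{AMT}.

\begin{lem}\label{lem:face}
For every $T\subseteq\vertx(P)$ there is a face $U$ of codimension at most
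$|T|/4$ such that $T\cap U$ is independent.
\end{lem}

\begin{proof}
Take a counterexample $(P,T)$ with $|T|$ minimal. For a face $U$, let $D(U)$ be
the union of the circuits in $T\cap U$, and put $\delta(U)=|T\setminus D(U)|$.
By minimality $T=D(P)$, so $T$ is cyclic and nonempty. Moreover,
\begin{equation}\label{eq:gain}
 \delta(U)\le4j-1\quad\text{for every face $U$ of codimension $j\ge1$,}
\end{equation}
since otherwise the lemma for $(U,D(U))$ would give the required face.

By \eqref{eq:gain} and Lemma~\ref{lem:step}, a facet of $P$ that misses an
element of $T$ misses exactly three. We call the sets missed in this way
\emph{triples}. If $\tau$ is a triple, then $T\setminus\tau$ is cyclic by
\eqref{eq:gain}. A cyclic subset of $T$ that avoids two elements of a triple
also avoids the third. In particular, distinct triples share at most one
element.

We claim that for any distinct triples $\tau,\sigma$,
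\begin{equation}\label{eq:two}
 D(W)\cap(\tau\cup\sigma)=\emptyset\quad\text{for some face $W$ of codimension $2$.}
\end{equation}
Let $U,U'$ be facets that miss $\tau,\sigma$, respectively. Let $W$ be a facet
of $U$ that contains $U\cap U'$ and misses an element of $\sigma\setminus\tau$.
Then $W$ misses at least two elements of the cyclic set $T\setminus\tau$, and
they lie in $\sigma$. This proves \eqref{eq:two}.

Next we find a circuit with four elements. Take a longest chain
$P=U_0\supset U_1\supset\dots\supset U_j$ in which $U_i$ is a facet of $U_{i-1}$
and $\delta(U_i)=4i-1$ for $1\le i\le j$. Triples exist, so $j\ge1$. No triple
has exactly two elements in $D(U_j)$, for otherwise Lemma~\ref{lem:step} and
\eqref{eq:gain} would extend the chain. Hence the functional defining any facet
of $P$ vanishes on $D(U_j)$ or on $T\setminus D(U_j)$. These functionals have no
common zero other than the origin, so the spans of the two sets meet only in the
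origin. Thus each circuit in $T$ lies in one of the two sets. It follows that
$C=D(U_{j-1})\setminus D(U_j)$ is cyclic. It has three or four elements, so it
is a circuit with sides $\{a,a'\}$ and $\{b,b'\}$.

A facet that misses $a$ and contains $b'$ must miss $b$. By symmetry, each pair
with one element from each side of $C$ lies in a triple. No triple is contained
in $C$. For example, if $\{a,a',b\}$ were a triple, then a facet that misses $b$
and contains $a$ would give a second triple through $a'$ and $b$. So the triples
that meet $C$ are
\[
 \tau_1=\{a,b,x\},\quad \tau_2=\{a',b',x'\},\quad
 \tau_3=\{a,b',y\},\quad \tau_4=\{a',b,y'\},
\]
where $x,x',y,y'\notin C$ and $\{x,x'\}\cap\{y,y'\}=\emptyset$.

\medskip\noindent
{\sc Case 1: $x\ne x'$ and $y\ne y'$}. Apply \eqref{eq:two} to $\tau_1$ and
$\tau_2$. The set $D(W)$ avoids $C$, hence all of $x,x',y,y'$. So
$\delta(W)\ge8$, contrary to \eqref{eq:gain}.

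\medskip\noindent
{\sc Case 2: $x=x'$ or $y=y'$}. By symmetry assume $x=x'$. Take a circuit
through $x$ in the cyclic set $T\setminus\tau_3$. The triples $\tau_1$ and
$\tau_2$ show that it contains $b$ and $a'$ on the side opposite to $x$. Then
$\tau_4$ shows that it contains $y'$ on the side of $x$. As the circuit avoids
$y$, we conclude that $y'\ne y$ and that $\{x,y,y'\}$ is not a triple.

A facet that misses $y$ and contains $a$ gives a triple $\sigma\ni y$ other than
$\tau_1,\dots,\tau_4$. So $\sigma$ avoids $C$ and has an element
$z\notin\{x,y,y'\}$. Apply \eqref{eq:two} to $\tau_1$ and $\sigma$. The set
$D(W)$ avoids $a,b,x,y,z$. Using $\tau_3$, $\tau_2$ and $\tau_4$ in turn, it
also avoids $b'$, $a'$ and $y'$. Again $\delta(W)\ge8$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:all}]
Let $T$ be a set of $m$ vertices. The face $U$ of Lemma~\ref{lem:face} satisfies
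$\dim U+1\ge d+1-\lfloor m/4\rfloor\ge m$, so Proposition~\ref{prop:indep}
applies.

Gallivan's polytopes, in the description of \cite{WW}, show that the threshold
is exact. Put $j=\lfloor m/4\rfloor$ and take the join of $j$ quadrilaterals and
$m-2j-1$ points. It has dimension $m+j-2$ and has $m+2j-1$ vertices. Let $T$
consist of the vertices of the quadrilaterals and $m-4j$ of the points. The $2j$
diagonals are disjoint nonadjacent pairs in $T$. Each of them needs a vertex
outside $T$ in one of its two branch sets, and there are only $2j-1$ such
vertices.

Finally, for $m=2k$ the condition $d+1\ge2k+\lfloor k/2\rfloor$ is equivalent to
$k\le(2d+3)/5$. Together with Gallivan's upper bound, this gives
$k(d)=\lfloor(2d+3)/5\rfloor$.
\end{proof}

\end{document}
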